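\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\gt}{\tilde{g}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Gamt}{\widetilde{\Gamma}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title[Uniqueness of Lipschitz developments]{Uniqueness of Lipschitz developments for the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compare two solutions of the Einstein vacuum equations through a first-order system that requires control of the curvature of only one of them. We deduce that every globally hyperbolic Lipschitz solution with smooth Cauchy data is isometric to an open subset of the maximal development of Choquet-Bruhat and Geroch. This holds in all dimensions, with no assumption of symmetry, gauge, or approximability by smooth solutions. Thus admitting Lipschitz metrics as weak solutions does not make general relativity any less deterministic.
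\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a connected manifold of dimension $n\geq 2$, and let $(\gamma,K)$ be a smooth solution of the vacuum constraint equations on $\Sigma$. The basic theorem on the Cauchy problem for
\begin{equation}\label{eq:eve}
\Rc(g)=0
\end{equation}
is due to Choquet-Bruhat \cite{CB} and Choquet-Bruhat and Geroch \cite{CBG} (see also \cite{SbierskiMGHD}). It provides a smooth globally hyperbolic development $(\Mt,\gt)$ of these data into which every other \emph{smooth} globally hyperbolic development embeds isometrically.

Equation \eqref{eq:eve} makes sense for much rougher metrics \cite{GT}. If $g$ is locally Lipschitz, its Christoffel symbols are locally bounded, and
\begin{equation}\label{eq:ricci}
R_{ab}=\partial_c\Gamma^c_{ab}-\partial_a\Gamma^c_{cb}+\Gamma^c_{ce}\Gamma^e_{ab}-\Gamma^c_{ae}\Gamma^e_{cb}
\end{equation}
is a distribution. We call $g$ a \emph{Lipschitz vacuum metric} if this distribution vanishes. Impulsive gravitational waves belong to this class. It is also one of the classes in which strong cosmic censorship is studied \cite{SbierskiHolonomy}. Low-regularity formulations of that conjecture \cite{Christodoulou} ask whether weak solutions can continue $\Mt$ past its boundary. There is a prior question, which to our knowledge has been open: do smooth data determine a weak solution even \emph{within} their domain of dependence? For instance, can a Lipschitz solution with Minkowskian data spontaneously develop curvature?

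The known uniqueness theorems ask more of the competing solution. Hughes, Kato, and Marsden \cite{HKM} solved the equations in wave coordinates in $H^s$, $s>n/2+1$. Geometric uniqueness at that level is due to Planchon and Rodnianski, and Chru\'sciel \cite{Chrusciel} used their argument to construct maximal developments for integer $s>n/2+1$. When $n=3$, the results of Klainerman and Rodnianski \cite{KRrough} and Smith and Tataru \cite{ST} reach $s>2$ in wave coordinates, and the theorem of Klainerman, Rodnianski, and Szeftel \cite{KRS} controls solutions with curvature in $L^2$. Luk and Rodnianski \cite{LR} treat curvature with a delta singularity, using a double null gauge and extra angular regularity. A general Lipschitz metric has none of these properties: it need not lie in $H^s$ for any $s>1$, and its curvature need not be a measure.

\subsection{Methods of proof}
Geometric uniqueness is usually proved by putting both solutions in wave coordinates. For a Lipschitz metric this fails at the first step. The wave equation has no $L^\infty$ estimates, so the new coordinates are not known to be $C^1$, and the Lipschitz bound on the metric is lost.

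For the Ricci flow, Kotschwar \cite{Kotschwar} found a way to compare two solutions $g$ and $\gt$ without solving a nonlinear gauge equation. He keeps the Bianchi one-form $B$, which measures the failure of the gauge condition, as an unknown alongside $h=g-\gt$. The resulting energy estimate involves only first derivatives of $h$, and the full curvature of $\gt$ alone. His theorem therefore needs only a Ricci bound for $g$. (For later uniqueness results for that flow, see \cite{Lee,HP}.) This asymmetry is what we need, since the Ricci tensor of a weak vacuum solution vanishes while the rest of its curvature is uncontrolled.

\subsection{A first-order comparison}
In \cite{Kotschwar}, the Bianchi identity yields an ordinary differential equation for $B$. For \eqref{eq:eve} there can be no such equation, because the identification of the two spacetimes is arbitrary. We instead use $B$ as the source of a \emph{linear} wave equation for a vector field $Y$. A first-order energy estimate shows that moving the identification along $Y$ removes all but a small fraction of $h$.

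The field $Y$ is controlled only in $H^2$, so this step cannot simply be repeated. However, the Hessian of the corrected identification is the sum of a term with a \emph{fixed} bound and a term that is small in $L^2$. Truncating it returns us to the original class of $C^{1,1}$ maps with no loss in the constants. Such truncations go back to Liu \cite{Liu} and Acerbi and Fusco \cite{AF}. Our use of them is modeled on the rigidity estimate of Friesecke, James, and M\"uller \cite{FJM}.

A \emph{Lipschitz development} of $(\Sigma,\gamma,K)$ is a smooth $(n+1)$-manifold $M$ with a time-oriented Lipschitz vacuum metric $g$ and a smooth spacelike embedding of $\Sigma$, on which $g$ induces the data $(\gamma,K)$. The data are taken in the weak sense \eqref{eq:data} below, which is the classical sense if $g\in C^1$. The development is \emph{globally hyperbolic} if every inextendible, locally Lipschitz causal curve meets $\Sigma$ exactly once. Throughout, $C^{1,1}$ means locally $C^{1,1}$, and isometries preserve time orientation.

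\begin{theorem}\label{thm:main}
Let $(M,g)$ be a globally hyperbolic Lipschitz development of smooth vacuum data $(\Sigma,\gamma,K)$, and let $(\Mt,\gt)$ be the smooth maximal development. Then there is a $C^{1,1}$ isometric embedding of $(M,g)$ into $(\Mt,\gt)$ which is the identity on $\Sigma$.
\end{theorem}

The regularity of the embedding is optimal, as one sees by pulling back $\gt$ by a $C^{1,1}$ diffeomorphism. The theorem follows from two local statements.

\begin{theorem}\label{thm:local}
Suppose that $(M,g)$ and $(\Mt,\gt)$ are Lipschitz developments of the same data, and that $\gt$ is $C^{1,1}$. Then every point of $\Sigma$ has a neighborhood in $M$ admitting a $C^{1,1}$ isometric embedding into $\Mt$ which is the identity on $\Sigma$.
\end{theorem}

Call a point \emph{regular} if it lies in a $C^{1,1}$ chart in which the components of $g$ are smooth. Let $\Sc$ be the closed set of points that are not regular. A $C^{1,1}$ isometry between smooth metrics is smooth, by the transformation law for the Christoffel symbols. These charts therefore form a smooth atlas on $M\setminus\Sc$.

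\begin{theorem}\label{thm:singular}
For any Lipschitz vacuum metric, every point of $\Sc$ lies on an inextendible causal curve contained in $\Sc$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:local}, $\Sc$ is disjoint from $\Sigma$. Every inextendible causal curve meets $\Sigma$, so $\Sc$ is empty by Theorem \ref{thm:singular}. With the atlas of regular charts, $(M,g)$ is a smooth globally hyperbolic vacuum spacetime. In the charts supplied by Theorem \ref{thm:local}, $\Sigma$ is smoothly embedded and carries the data $(\gamma,K)$. Now apply \cite{CBG}.
\end{proof}

\begin{corollary}
If the maximal development $(\Mt,\gt)$ is a proper open submanifold of a Lipschitz vacuum spacetime $(M,g)$, then $\Sigma$ is not a Cauchy hypersurface of $M$.
\end{corollary}
\begin{proof}
Otherwise Theorem \ref{thm:main} gives an injective isometry $M\to\Mt$. Its restriction to $\Mt$ agrees with the identity to first order along $\Sigma$, and so is the identity. Hence $M=\Mt$.
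\end{proof}

We do not claim uniqueness when \emph{both} solutions are merely Lipschitz and the data are rough. Nor do we treat the larger class of continuous metrics with square-integrable connection. Theorem \ref{thm:singular} contains a continuation criterion for smooth solutions. The criteria of \cite{KRbreakdown,Wang} assume bounds only on the deformation tensor of a special foliation of a smooth four-dimensional spacetime. Ours assumes a bound on the whole connection, but in arbitrary coordinates and any dimension.

\section{Preliminaries}
We write $d=n+1$ and $x=(t,x')\in\RR^d$. The Minkowski metric is $\eta$, $|\cdot|$ is the Euclidean norm of the components of a tensor, and $D_r(x)$ is a Euclidean ball, with $D_r=D_r(0)$. Unless we say otherwise, $C$ depends only on $n$. We will work on the convex sets
\[
\Omega=\{\,t>-1,\ |x'|<2(1-t)\,\}\subset D_5,\qquad \Omega_s=\Omega\cap\{t<s\},\quad -\tfrac12\leq s\leq 1 .
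\]
Their faces are spacelike for every metric close to $\eta$. If $x\in\Omega_s$ and $r\leq 20$, then $D_r(x)\cap\Omega_s$ contains a ball of radius $r/C$. For $f$ defined on $\Omega_s$, let $\Mc f$ be the maximal function of its extension by zero. Integration along rays from $x$ gives, for Lipschitz $u$,
\begin{equation}\label{eq:rays}
\int_{D_r(x)\cap\Omega_s}|u-u(x)|\leq Cr^{d+1}\Mc(\partial u)(x).
\end{equation}
Integration in $t$ gives
\begin{equation}\label{eq:poincare}
\|u\|_{L^2(\Omega)}\leq\|\partial_tu\|_{L^2(\Omega)}\quad\text{if $u=0$ for $t\leq0$}.
\end{equation}

For a Lipschitz metric $g$ and a compactly supported Lipschitz vector field $X$, set
\[
I_V(X)=\int_V\big((\dv X)^2-\nabla_aX^b\nabla_bX^a\big)\,d\mu_g .
\]
This expression is invariant under $C^{1,1}$ changes of coordinates. For smooth $g$ and $X$,
\begin{equation}\label{eq:div}
\dv\big(\nabla_XX-(\dv X)X\big)=\Rc(X,X)+\nabla_aX^b\nabla_bX^a-(\dv X)^2 .
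\end{equation}
By approximation, $I_M(X)$ is the pairing of \eqref{eq:ricci} with $X^aX^b\sqrt{|\det g|}$. By polarization, $g$ is vacuum if and only if $I_M(X)=0$ for all $X$.

Let $\Sigma=\{t=0\}$ be spacelike, with $t$ increasing to the future. Let $\nu$ be its future unit normal, and write $X=Z+f\nu$ along $\Sigma$, with $Z$ tangent. We say that $g$ \emph{induces} $(\gamma,K)$ if $\gamma$ is the induced metric and, for all $X$ supported in such a chart,
\begin{equation}\label{eq:data}
I_{\{\pm t>0\}}(X)=\pm\int_\Sigma\big(K(Z,Z)-f^2\operatorname{tr}_\gamma K+2Z(f)\big)\,d\mu_\gamma .
\end{equation}
If $g$ is a vacuum metric that is smooth up to $\Sigma$ on one side, then the identity for that side follows from \eqref{eq:div} and the divergence theorem, with $K(Z,Z)=g(\nabla_Z\nu,Z)$. The next lemma extends this to $C^1$ vacuum metrics. It is known (see \cite{CGHKS}), and we include the short proof.

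\begin{lemma}\label{lem:mollify}
Let $g$ be a Lipschitz vacuum metric on an open subset of $\RR^d$, and let $g_\delta$ be its convolution with a mollifier of scale $\delta$. Then $\Rc(g_\delta)\to0$ in $L^2_{\rm loc}$.
\end{lemma}
\begin{proof}
Schematically, $\Rc(g)=\partial(\alpha(g)f)+\beta(g)ff$, where $f=\partial g$ is bounded and $\alpha$, $\beta$ are smooth. We subtract $(\Rc(g))_\delta=0$ from $\Rc(g_\delta)$. The difference of the quadratic terms tends to zero by dominated convergence. What remains is
\[
\partial\big(\alpha(g)f_\delta-(\alpha(g)f)_\delta\big)+\partial\big(\alpha(g_\delta)-\alpha(g)\big)f_\delta+\big(\alpha(g_\delta)-\alpha(g)\big)\partial f_\delta .
\]
The first term tends to zero by Friedrichs' commutator lemma. The second does because $\alpha(g_\delta)\to\alpha(g)$ in $H^1_{\rm loc}$. The third does because $|g_\delta-g|=O(\delta)$ and $\delta\,\partial f_\delta\to0$ in $L^2_{\rm loc}$.
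\end{proof}

Now let $g$ and $\gt$ be smooth metrics on a coordinate domain, satisfying
\begin{equation}\label{eq:kappa}
|g-\eta|+|\partial g|+|\gt-\eta|+|\partial\gt|+|\partial^2\gt|\leq\kappa\leq\tfrac1{10}.
\end{equation}
No bound on $\partial^2g$ is assumed. Define
\[
h=g-\gt,\qquad B_\nu=g^{\alpha\beta}\big(\partial_\alpha h_{\beta\nu}-\tfrac12\partial_\nu h_{\alpha\beta}\big),\qquad P=g^{\alpha\beta}\partial_\alpha\partial_\beta .
\]
The following is a coordinate form of the identity for the difference of Ricci tensors on which \cite{Kotschwar} is based.

\begin{lemma}\label{lem:rcdiff}
Under \eqref{eq:kappa},
\[
Ph_{\mu\nu}-\partial_\mu B_\nu-\partial_\nu B_\mu=-2\big(\Rc(g)-\Rc(\gt)\big)_{\mu\nu}+O\big(\kappa(|h|+|\partial h|)\big).
\]
\end{lemma}
\begin{proof}
Put $H_\nu(g)=g^{\alpha\beta}(\partial_\alpha g_{\beta\nu}-\frac12\partial_\nu g_{\alpha\beta})$. Then
\[
2\Rc(g)_{\mu\nu}=-Pg_{\mu\nu}+\partial_\mu H_\nu(g)+\partial_\nu H_\mu(g)+Q_{\mu\nu}(g,\partial g),
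\]
with $Q$ quadratic in $\partial g$. Subtract the same formula for $\gt$, and use
\[
H_\nu(g)-H_\nu(\gt)=B_\nu+(g^{\alpha\beta}-\gt^{\alpha\beta})\big(\partial_\alpha\gt_{\beta\nu}-\tfrac12\partial_\nu\gt_{\alpha\beta}\big).
\]
The error consists of the derivatives of the last term, the term $(g^{\alpha\beta}-\gt^{\alpha\beta})\partial_\alpha\partial_\beta\gt_{\mu\nu}$, and $Q(g,\partial g)-Q(\gt,\partial\gt)$. Each is $O(\kappa(|h|+|\partial h|))$.
\end{proof}

\section{Evolution equations}
We first derive an equation for the part of $h$ that remains after an infinitesimal change of gauge.

\begin{lemma}\label{lem:k}
Assume \eqref{eq:kappa}, and suppose that $Y_\nu$ is a smooth solution of $PY_\nu=B_\nu$. Let $Y^\mu=\eta^{\mu\nu}Y_\nu$ and $k_{\mu\nu}=h_{\mu\nu}-\partial_\mu Y_\nu-\partial_\nu Y_\mu$. Then
\begin{align}
|Pk|&\leq2|\Rc(g)-\Rc(\gt)|+C\kappa\big(|h|+|\partial h|+|\partial k|\big),\label{eq:pk}\\
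|\Gamma^\mu_{\alpha\beta}-\Gamt^\mu_{\alpha\beta}-\partial_\alpha\partial_\beta Y^\mu|&\leq C|\partial k|+C\kappa\big(|h|+|\partial h|\big),\label{eq:gamma}\\
|\partial h|&\leq C|\Gamma-\Gamt|+C\kappa|h|.\label{eq:dh}
\end{align}
\end{lemma}
\begin{proof}
The second derivatives of $Y$ are determined algebraically by $\partial(h-k)$:
\begin{equation}\label{eq:korn}
2\partial_\alpha\partial_\beta Y_\nu=\partial_\alpha(h-k)_{\beta\nu}+\partial_\beta(h-k)_{\alpha\nu}-\partial_\nu(h-k)_{\alpha\beta}.
\end{equation}
Differentiating the equation for $Y$ gives $P\partial_\mu Y_\nu=\partial_\mu B_\nu-\partial_\mu g^{\alpha\beta}\,\partial_\alpha\partial_\beta Y_\nu$. Hence
\[
Pk_{\mu\nu}=Ph_{\mu\nu}-\partial_\mu B_\nu-\partial_\nu B_\mu+O(\kappa|\partial^2Y|),
\]
and \eqref{eq:pk} follows from Lemma \ref{lem:rcdiff} and \eqref{eq:korn}. Next,
\[
\Gamma^\mu_{\alpha\beta}-\Gamt^\mu_{\alpha\beta}=\tfrac12\eta^{\mu\nu}(\partial_\alpha h_{\beta\nu}+\partial_\beta h_{\alpha\nu}-\partial_\nu h_{\alpha\beta})+O\big(\kappa(|h|+|\partial h|)\big),
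\]
which with \eqref{eq:korn} gives \eqref{eq:gamma}. For \eqref{eq:dh}, subtract from $\partial_\alpha g_{\beta\nu}=g_{\mu\nu}\Gamma^\mu_{\alpha\beta}+g_{\beta\mu}\Gamma^\mu_{\alpha\nu}$ the same identity for $\gt$.
\end{proof}

We will also need equations for the curvature on the regular set of a Lipschitz vacuum metric $g$. There the tensors $\nabla^m\Rm$ are smooth with respect to the regular charts. Their components $T_m$ in the original coordinates $x$ are therefore locally Lipschitz. Put $a_m=|T_m|$ for $m\geq0$, and $a_{-1}=1$.

\begin{lemma}\label{lem:curv}
Suppose $|g-\eta|+|\partial g|\leq\frac1{10}$. On the regular set, with constants depending on $n$ and $m$, the following hold.
\begin{enumerate}
\item Each component of $T_m$ has the form $\partial_cu^c+w$ in the sense of distributions, with $|u|+|w|\leq Ca_{m-1}$. Moreover, $|\partial T_m|\leq C(a_m+a_{m+1})$.
\item Regard $T_m$ as a family of two-forms $F_{ab}=\nabla_{c_1}\cdots\nabla_{c_m}R_{abpq}$, indexed by $(c_1,\dots,c_m,p,q)$. Then, almost everywhere,
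\[
|\partial_{[c}F_{ab]}|+|g^{ca}\partial_cF_{ab}|\leq Ca_m+C\sum_{i+j=m-1,\ i,j\geq0}a_ia_j .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The formula $\nabla T=\partial T+\Gamma\ast T$ holds almost everywhere, and $\Gamma$ is bounded. This gives (1), except for the representation of $T_0$. For that, we use $\Rm=\partial\Gamma+\Gamma\ast\Gamma$, which holds in the coordinates $x$ in the sense of distributions. To see this, approximate the transition map to a regular chart by smooth maps in $C^1\cap H^2$, and pass to the limit.

The Bianchi identity and \eqref{eq:eve} give $\nabla_{[c}R_{ab]pq}=0$ and $\nabla^aR_{abpq}=0$. Apply $\nabla^m$ and commute derivatives. The commutators are sums of terms $\nabla^i\Rm\ast\nabla^j\Rm$ with $i+j=m-1$. Replacing $\nabla$ by $\partial$ costs $O(a_m)$, and (2) follows.
\end{proof}

\section{The energy argument}
We begin with the truncation lemma, in a version that preserves vanishing in the past.

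\begin{lemma}\label{lem:trunc}
There is $C_1=C_1(n)$ with the following property. Suppose that $u:\overline\Omega\to\RR^d$ is smooth and vanishes for $t\leq0$, and that $|\partial^2u|\leq\lambda+|f|$, where $\lambda>0$ and $f\in L^2(\Omega)$. Then there is $v\in C^{1,1}(\RR^d,\RR^d)$, vanishing for $t\leq0$, with
\[
\|\partial^2v\|_{L^\infty(\RR^d)}\leq C_1\lambda,\qquad\|\partial^2(u-v)\|_{L^2(\Omega)}\leq C_1\|f\|_{L^2(\Omega)}.
\]
\end{lemma}
\begin{proof}
Let $G=\{x\in\Omega:\Mc f(x)\leq\lambda\}$, and let $u_x$ be the first-order Taylor polynomial of $u$ at $x$. On $G$ we have $\Mc(\partial^2u)\leq2\lambda$. Taylor's formula, integrated along rays as in \eqref{eq:rays}, gives
\begin{equation}\label{eq:taylor}
\int_{D_r(x)\cap\Omega}\big(|u-u_x|+r|\partial(u-u_x)|\big)\leq C\lambda r^{d+2},\qquad x\in G,\ r>0 .
\end{equation}
Let $x,z\in G$ and $r=|x-z|$. The set $D_r(x)\cap\Omega\subset D_{2r}(z)$ contains a ball of radius $r/C$. Applying \eqref{eq:taylor} at $x$ and at $z$ bounds the affine function $u_x-u_z$ and its gradient on this ball. It follows that
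\begin{equation}\label{eq:whitney}
|(u_x-u_z)(z)|+|x-z|\,|\partial(u_x-u_z)|\leq C\lambda|x-z|^2 .
\end{equation}
If $x=(t,x')\in G$ and $t>0$, then $u$ vanishes on the ball of radius $t/4$ about $(-t/2,x')$, which lies in $D_{2t}(x)\cap\Omega$. So \eqref{eq:taylor} gives $|u(x)|+t|\partial u(x)|\leq C\lambda t^2$. Therefore, if we set $u_z=0$ for all $z\in\{t\leq0\}$, the inequality \eqref{eq:whitney} holds on $G\cup\{t\leq0\}$, and these jets are bounded by $C\lambda$.

Whitney's extension theorem \cite[Chapter VI]{Stein} provides $v$ with these jets and with $|\partial^2v|\leq C\lambda$. Then $\partial^2v=\partial^2u$ almost everywhere on $G$. By the maximal theorem, $\lambda^2|\Omega\setminus G|\leq C\|f\|_{L^2}^2$. Hence
\[
\int_\Omega|\partial^2(u-v)|^2\leq\int_{\Omega\setminus G}(C\lambda+|f|)^2\leq C\|f\|_{L^2}^2 .\qedhere
\]
\end{proof}

The main estimate concerns smooth metrics that need not be vacuum. Its constants do not depend on the second derivatives of $g$.

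\begin{proposition}\label{prop:main}
There are positive constants $\eps_0$, $\Lambda$, and $C$, depending only on $n$, such that the following holds for $0<\eps\leq\eps_0$. Suppose that $g$ and $\gt$ are smooth metrics on $D_6$ which agree for $t\leq0$ and satisfy
\[
\|g-\eta\|_{C^1}+\|\gt-\eta\|_{C^2}\leq\eps .
\]
Let $\Ac$ be the set of smooth maps $\varphi:\RR^d\to\RR^d$ with $|\partial^2\varphi|\leq\Lambda\eps$ and $\varphi(x)=x$ for $t\leq0$. Then
\[
\inf_{\varphi\in\Ac}\|g-\varphi^*\gt\|_{H^1(\Omega)}\leq C\rho,\qquad\text{where}\quad\rho=\|\Rc(g)\|_{L^2(D_6)}+\|\Rc(\gt)\|_{L^2(D_6)} .
\]
\end{proposition}
\begin{proof}
The Hessian of a map $\varphi$ with respect to $g$ and $\gt$ is
\[
A(\varphi)=\partial^2\varphi-\Gc(x,\varphi,\partial\varphi),\qquad
\Gc^\mu_{ab}(x,z,p)=\Gamma^c_{ab}(x)p^\mu_c-\Gamt^\mu_{\alpha\beta}(z)p^\alpha_ap^\beta_b .
\]
For $z\in D_6$ and $|p-\mathrm{Id}|\leq1$, both $|\Gc|$ and the Lipschitz constant of $\Gc$ in $(z,p)$ are at most $C_0\eps$, where $C_0=C_0(n)$. We fix $\Lambda=C_0C_1$ once and for all. On $\overline\Omega$, every $\varphi\in\Ac$ satisfies $|\varphi-x|+|\partial\varphi-\mathrm{Id}|\leq2\Lambda\eps$. If $\eps_0$ is small, $\varphi$ is thus a diffeomorphism from a neighborhood of $\overline\Omega$ onto a subset of $D_6$. Our energy is
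\[
\Ec(\varphi)=\|A(\varphi)\|_{L^2(\Omega)} .
\]
All norms below are taken over $\Omega$.

Fix $\varphi\in\Ac$, and use $y=\varphi(x)$ as coordinates. In them, $\varphi^*\gt$ has components $\gt_{\mu\nu}(y)$, and the pair $(g,\varphi^*\gt)$ satisfies \eqref{eq:kappa} with $\kappa=C\eps$. Form $h$, $B$, and $P$ for this pair in the coordinates $y$, and regard the components as functions on $\Omega$. Their $H^1$ norms with respect to $x$ and $y$ are comparable. Since $A(\varphi)$ is a tensor,
\begin{equation}\label{eq:A}
A(\varphi)^\mu_{ab}=-\partial_a\varphi^\alpha\,\partial_b\varphi^\beta\,\big(\Gamma^\mu_{\alpha\beta}-\Gamt^\mu_{\alpha\beta}\big),
\end{equation}
where the Christoffel symbols on the right refer to $y$. As $h=0$ for $t\leq0$, \eqref{eq:dh} and \eqref{eq:poincare} give, for small $\eps_0$,
\begin{equation}\label{eq:hE}
\|h\|_{H^1}\leq C\Ec(\varphi).
\end{equation}

In the coordinates $x$, the operator $P$ is $g^{ab}\partial_a\partial_b$ plus a first-order operator with coefficients $O(\eps)$. The faces of $\Omega$ are spacelike. So the basic energy estimate, which uses only the $C^1$ norm of $g$, gives
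\begin{equation}\label{eq:energy}
\|u\|_{H^1}\leq C\|Pu\|_{L^2}
\end{equation}
for smooth $u$ vanishing for $t\leq0$. The functions $B_\nu$ are smooth near $\overline\Omega$ and vanish for $t\leq0$. Hence $PY_\nu=B_\nu$ has a smooth solution on $\overline\Omega$ that vanishes for $t\leq0$, and
\begin{equation}\label{eq:Y}
\|Y\|_{H^1}\leq C\Ec(\varphi).
\end{equation}
Define $k$ as in Lemma \ref{lem:k}. We apply \eqref{eq:energy} to $k$ and use \eqref{eq:pk} and \eqref{eq:hE}. After absorbing the term $C\eps\|\partial k\|_{L^2}$, we obtain
\begin{equation}\label{eq:kE}
\|k\|_{H^1}\leq C\big(\eps\Ec(\varphi)+\rho\big).
\end{equation}

Let $f^\mu_{ab}=A(\varphi)^\mu_{ab}+\partial_a\partial_bY^\mu$, with derivatives now taken in $x$. By the chain rule,
\[
\partial_a\partial_bY^\mu=\partial_a\varphi^\alpha\partial_b\varphi^\beta\,\partial_\alpha\partial_\beta Y^\mu+O(\eps|\partial Y|).
\]
Combining this with \eqref{eq:A}, \eqref{eq:gamma}, \eqref{eq:hE}, \eqref{eq:Y}, and \eqref{eq:kE}, we find
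\begin{equation}\label{eq:f}
\|f\|_{L^2}\leq C\big(\eps\Ec(\varphi)+\rho\big).
\end{equation}
The map $u^\mu=\varphi^\mu+Y^\mu-x^\mu$ vanishes for $t\leq0$ and satisfies
\[
\partial^2u=\Gc(x,\varphi,\partial\varphi)+f .
\]
The first term on the right is bounded by $C_0\eps$, regardless of the size of $\partial^2\varphi$. We may therefore apply Lemma \ref{lem:trunc} with $\lambda=C_0\eps$. It gives a map $\varphi'=x+v$ which is the identity for $t\leq0$ and satisfies $|\partial^2\varphi'|\leq\Lambda\eps$. Furthermore,
\[
A(\varphi')=\partial^2(v-u)+f+\Gc(x,\varphi,\partial\varphi)-\Gc(x,\varphi',\partial\varphi'),
\]
and $\varphi'-\varphi=Y+(v-u)$. By \eqref{eq:poincare}, \eqref{eq:Y}, and \eqref{eq:f},
\[
\Ec(\varphi')\leq C\|f\|_{L^2}+C\eps\big(\|Y\|_{H^1}+\|v-u\|_{H^1}\big)\leq C\big(\eps\Ec(\varphi)+\rho\big).
\]

Convolving $v$ with nonnegative mollifiers supported in $\{t>0\}$ produces elements of $\Ac$ that converge to $\varphi'$ in $H^2(\Omega)$ and in $C^1(\overline\Omega)$. Thus $E=\inf_\Ac\Ec$ satisfies $E\leq C(\eps\Ec(\varphi)+\rho)$ for every $\varphi\in\Ac$, and so $E\leq C(\eps E+\rho)$. Since $E$ is finite, $E\leq2C\rho$ once $C\eps_0\leq\frac12$. The proposition now follows from \eqref{eq:hE}.
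\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Choose charts on $M$ and $\Mt$, centered at the given point, which agree on $\Sigma=\{t=0\}$ and in which $t$ increases to the future. At each point of $\Sigma$ there is a unique linear isometry $TM\to T\Mt$ that fixes $T\Sigma$ and matches the future unit normals. Let $w(x')$ be the image of $\partial_t$; it is a Lipschitz function of $x'$. Fix $\chi\in C_c^\infty(\RR^n)$ with integral one, and set
\[
\psi(t,x')=(0,x')+t\int w(x'-tz)\chi(z)\,dz .
\]
After integrating by parts in $z$, each first derivative of $\psi$ is a constant plus an expression $\int w(x'-tz)\chi_1(z)\,dz$ with $\chi_1\in C_c^\infty$. So $\psi$ is $C^{1,1}$. Along $\Sigma$, its differential is the linear isometry above. Replacing $g$ by $\psi_*g$, we may assume that $g$ and $\gt$ are defined on the same chart and agree at $t=0$.

Let $g'$ equal $g$ for $t\geq0$ and $\gt$ for $t\leq0$. This metric is Lipschitz. It is vacuum because the contributions \eqref{eq:data} of the two sides cancel. After a linear change of coordinates preserving $\{t>0\}$ and a dilation, we may assume that
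\[
\|g'-\eta\|_{W^{1,\infty}(D_7)}+\|\gt-\eta\|_{W^{2,\infty}(D_7)}\leq\eps_0 .
\]
Mollify both metrics with a nonnegative kernel supported in $\{t>0\}$. Then $g'_\delta=\gt_\delta$ for $t\leq0$, and both Ricci tensors tend to zero in $L^2(D_6)$ by Lemma \ref{lem:mollify}. Proposition \ref{prop:main} gives maps $\varphi_\delta\in\Ac$ with $\|g'_\delta-\varphi_\delta^*\gt_\delta\|_{H^1(\Omega)}\to0$.

A subsequence of the $\varphi_\delta$ converges in $C^1(\overline\Omega)$ to a $C^{1,1}$ embedding $\varphi$, which is the identity for $t\leq0$ and satisfies $\varphi^*\gt=g'$. This is the required isometry on the future side of $\Sigma$. Reversing time gives one on the past side. The two agree to first order along $\Sigma$, so they join to a $C^{1,1}$ isometry near the given point. \qed

\subsection{Proof of Theorem \ref{thm:singular}}
The main step is to show that regularity propagates across spacelike hypersurfaces. To use Theorem \ref{thm:local} for this, we must first show that the geometry on the past side is smooth up to the hypersurface. In the next two lemmas we assume:
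\begin{itemize}
\item[$(\ast)$] $g$ is a Lipschitz vacuum metric on $D_6$, $|g-\eta|+|\partial g|\leq\eps_1$ for a sufficiently small $\eps_1(n)$, and every point of $D_6\cap\{t<0\}$ is regular.
\end{itemize}
Constants may now depend on $g$ and on the order of differentiation, but not on $s$.

\begin{lemma}\label{lem:bounds}
Under $(\ast)$, every $a_m$ is bounded on $\Omega_0$.
\end{lemma}
\begin{proof}
Fix $m$ and $s\in[-\frac12,0)$. The set $\overline{\Omega}_s$ is compact and regular, so all the norms below are finite. We first prove an interpolation inequality, following \cite{MS} and \cite[Section 12]{Hamilton}.

Let $x\in\Omega_s$ and $0<r\leq1$. Choose a smooth function $\chi$ of integral one, supported in $D_r(x)\cap\Omega_s$, with $|\chi|+r|\partial\chi|\leq Cr^{-d}$. By Lemma \ref{lem:curv}(1) and integration by parts, $|\int T_j\chi|\leq Cr^{-1}\Mc a_{j-1}(x)$. By \eqref{eq:rays}, $|T_j(x)-\int T_j\chi|\leq Cr\Mc(a_j+a_{j+1})(x)$. Taking $r^2=\Mc a_{j-1}/\Mc(a_{j-1}+a_j+a_{j+1})$ (or letting $r\to0$ if the numerator vanishes), we obtain
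\[
a_j\leq C(\Mc a_{j-1})^{1/2}\big(\Mc(a_{j-1}+a_j+a_{j+1})\big)^{1/2},\qquad j\geq0 .
\]
For $-1\leq j\leq m$, put $p_j=2(m+1)/(j+1)\in[2,\infty]$ and
\[
N_j=\max_{-1\leq i\leq j}\|a_i\|_{L^{p_i}(\Omega_s)} .
\]
H\"older's inequality and the maximal theorem give $N_j^2\leq CN_{j-1}N_{j+1}$ for $0\leq j<m$. Since $N_{-1}=1$, it follows that $N_j\leq CN_m^{(j+1)/(m+1)}$. The case $j=m-1$ implies $N_m\leq C(1+\|a_m\|_{L^2(\Omega_s)})$. If $i+j=m-1$, then $1/p_i+1/p_j=1/2$, and therefore
\begin{equation}\label{eq:tame}
\|a_ia_j\|_{L^2(\Omega_s)}\leq CN_m\leq C\big(1+\|a_m\|_{L^2(\Omega_s)}\big).
\end{equation}

Now sum the Maxwell stress tensors of the two-forms in Lemma \ref{lem:curv}(2):
\[
Q^a{}_b=\sum_F\big(F^{ac}F_{bc}-\tfrac14\delta^a_bF^{ce}F_{ce}\big).
\]
These functions are Lipschitz on $\overline\Omega_s$, and that lemma gives
\[
|\partial_aQ^a{}_0|\leq Ca_m\Big(a_m+\sum_{i+j=m-1}a_ia_j\Big).
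\]
For small $\eps_1$, the density $-Q^0{}_0$ is comparable to $a_m^2$, and the outward flux of $-Q^a{}_0$ through the lateral face of $\Omega$ is nonnegative. Let $e(s)$ be the integral of $a_m^2$ over $\overline\Omega\cap\{t=s\}$. The divergence theorem and \eqref{eq:tame} yield
\[
e(s)\leq Ce(-1)+C+C\int_{-1}^se(\sigma)\,d\sigma,\qquad-\tfrac12\leq s<0 .
\]
By Gronwall's inequality, $a_m\in L^2(\Omega_0)$ for every $m$. Since $|\partial T_m|\leq C(a_m+a_{m+1})$, finitely many applications of the first-order Sobolev inequality on $\Omega_0$ show that every $a_m$ is bounded.
\end{proof}

\begin{lemma}\label{lem:chart}
Under $(\ast)$, there is a $C^{1,1}$ chart $y$ about the origin in which the components of $g$ are smooth on $\{t<0\}$, with all derivatives bounded there.
\end{lemma}
\begin{proof}
We use normal coordinates about $o=(-r,0)$, where $r$ is small, and identify the tangent space at $o$ with $\RR^d$. On the regular set, $|\nabla dx^a|\leq C$ almost everywhere. So the $x$-components of a parallel field $E$ along a smooth curve $c$ satisfy $|\dot E|\leq C|\dot c||E|$. (This holds for almost every translate of $c$ in a regular chart, and then for $c$ by continuity.)

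Let $V$ be the open set of $v$ with $|v'|<v^0$ for which the geodesic $\exp_o(\sigma v)$, $0\leq\sigma\leq1$, exists and lies in $\Omega_0$. By the estimate above, $t$ increases along these geodesics, their Euclidean length is at most $4r$, and parallel transport along them is $\mathrm{Id}+O(r)$. In particular, $v$ belongs to $V$ if $|v'|<v^0$ and $v$ is a limit of points $v_j\in V$ with $\sup_jt(\exp_ov_j)<0$.

Transport the coordinate frame at $o$ along these geodesics. Let $\theta=\theta_idv^i$ be the dual coframe and $\omega=\omega_idv^i$ the connection matrix, both pulled back to $V$. Let $R^{(m)}$ denote the frame components of $\nabla^m\Rm$, which are bounded by Lemma \ref{lem:bounds}. Cartan's structure equations give
\begin{gather*}
\theta_i(v)=e_i+\int_0^1\omega_i(\sigma v)\,\sigma v\,d\sigma,\qquad
\omega_i(v)=\int_0^1R^{(0)}(\sigma v)\big(\sigma v,\theta_i(\sigma v)\big)\,d\sigma,\\
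dR^{(m)}=R^{(m+1)}\ast\theta+R^{(m)}\ast\omega .
\end{gather*}
The first line is a linear system for $(\theta,\omega)$ whose integral operator has norm $O(r)$ along each segment. So $\theta=\mathrm{Id}+O(r)$ and $\omega=O(r)$.

Suppose that the derivatives of $\theta$ and $\omega$ of order at most $l$ are bounded on $V$. The second line then bounds the derivatives of order at most $l+1$ of every $R^{(m)}$. Differentiate the first line $l+1$ times. The top-order terms again appear with a factor $O(r)$, uniformly in $l$, and can be absorbed. By induction, all derivatives of $\theta$, and hence of $\exp_o^*g$, are bounded on $V$.

The map $\Phi=x\circ\exp_o$ has $d\Phi=\mathrm{Id}+O(r)$ on $V$. Consider the convex set
\[
W=\{\,t<0,\ |x'|<(t+r)/2\,\}.
\]
A lift under $\Phi$ of the segment from $o$ to a point of $W$ stays in the cone $|v'|\leq\frac34v^0$. By the closedness property of $V$ noted above, the whole segment lifts. This defines a right inverse $y:W\to V$ of $\Phi$ with $dy=\mathrm{Id}+O(r)$. The Christoffel symbols are bounded in both coordinate systems, so their transformation law shows that $\partial^2y$ is bounded on $W$. Finally, $W$ contains $D_{r/4}\cap\{t<0\}$. Extend $y$ across $t=0$ as a $C^{1,1}$ map and restrict it to a small neighborhood of the origin.
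\end{proof}

\begin{proposition}\label{prop:cross}
Let $g$ be a Lipschitz vacuum metric, and let $S$ be a smooth hypersurface which is spacelike at $q\in S$. If all points near $q$ that lie strictly on the past side of $S$ are regular, then $q$ is regular.
\end{proposition}
\begin{proof}
After straightening $S$, making a linear change of coordinates, and dilating, we may assume that $q=0$ and that $(\ast)$ holds. Take the chart $y$ of Lemma \ref{lem:chart}, translated so that $y(q)=0$, and use it to define the smooth structure near $q$.

The function $t$ is $C^{1,1}$ in $y$, so $t\leq\ell(y)+L|y|^2$ near $0$, where $\ell=dt_q$ and $L$ is a constant. For large $L$, the Euclidean ball $U=\{\ell(y)+L|y|^2<0\}$ lies in the chart and in $\{t<0\}$. Hence $g$ is smooth on $\overline U$. Near $q$, the sphere $\partial U$ is spacelike and inherits from $\overline U$ smooth data $(\gamma,K)$ satisfying the constraints. The identity \eqref{eq:data} holds on the past side of $\partial U$ by smoothness. It then holds on the future side because $I_M=0$.

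By \cite{CB}, these data have a smooth development near $q$. By Theorem \ref{thm:local}, a neighborhood of $q$ embeds in that development by a $C^{1,1}$ isometry. So $q$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
We use the proximal aiming construction of \cite[Chapter 4]{CLSW}. Work in a small smooth chart in which $dt$ is timelike and $t$ increases to the future. Let $\mathcal C(z)$ be the set of causal vectors $v$ at $z$ with $dt(v)=-1$. It is compact and convex, and depends continuously on $z$.

Suppose that $z\in\Sc$ is a point of $\Sc$ nearest to $x$ in the Euclidean metric. We claim that $\langle x-z,v\rangle\leq0$ for some $v\in\mathcal C(z)$. If not, the ball $D_{|x-z|}(x)$ consists of regular points, its boundary is spacelike at $z$, and it lies on the past side. This contradicts Proposition \ref{prop:cross}.

Given $x_0\in\Sc$ and $\delta>0$, define $x_{i+1}=x_i+\delta v_i$. Here $z_i$ is a point of $\Sc$ nearest to $x_i$, and $v_i\in\mathcal C(z_i)$ satisfies $\langle x_i-z_i,v_i\rangle\leq0$. Then
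\[
\operatorname{dist}(x_{i+1},\Sc)^2\leq|x_i+\delta v_i-z_i|^2\leq\operatorname{dist}(x_i,\Sc)^2+C\delta^2 .
\]
The construction can be continued while $i\delta\leq\sigma$, where $\sigma>0$ is locally uniform in $x_0$, and $\operatorname{dist}(x_i,\Sc)^2\leq C\sigma\delta$ throughout. As $\delta\to0$, a subsequence of the resulting polygons converges to a Lipschitz curve $c:[0,\sigma]\to\Sc$. By the convexity and continuity of $\mathcal C$, we have $\dot c\in\mathcal C(c)$ almost everywhere.

Repeat this construction indefinitely, using a locally finite family of charts. We obtain a past-directed causal curve in $\Sc$. It has no endpoint, because the lengths of the successive pieces are locally bounded below, whereas a causal curve has finite length near an endpoint. The same argument with time reversed gives a future-inextendible causal curve from $x_0$ in $\Sc$. Joining the two completes the proof.
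\end{proof}

\end{document}
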